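\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\bG}{\mathbf G}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\hL}{\widehat L}
\newcommand{\tL}{\widetilde L}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
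\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\cores}{cor}

\title[The Modular Isomorphism Problem in class $2$ and odd order]{On the Modular Isomorphism Problem for groups of nilpotency class $2$ and odd order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for an odd prime $p$ every finite $p$-group of nilpotency class $2$ is determined up to isomorphism by its group algebra over any field of characteristic $p$. No assumption is made on the center, the derived subgroup or the number of generators. The proof uses no classification of groups. Instead we show that the gradings defined by two group bases can be deformed into each other, and we follow commutators and powers along the deformation. Groups of even order are not covered.
\end{abstract}

\maketitle

\section{Introduction and main result}

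Let $F$ be a field of characteristic $p>0$ and $G$ a finite $p$-group. The modular isomorphism problem, which is included in Brauer's list \cite{Bra63}, asks if $G$ can be recovered from the $F$-algebra $FG$. The answer is positive for abelian groups \cite{Des56} and negative for certain $2$-groups of nilpotency class $3$ \cite{GLMdR22}. The case of class $2$ was singled out by Sandling in 1985 \cite{San85} and has remained open for every prime, even over the prime field $\F_p$.

Let us recall what is known for groups of class $2$. Over $\F_p$ the answer is positive when the derived subgroup is elementary abelian, by a theorem of Sandling \cite{San89} which extends work of Passi and Sehgal \cite{PS72}. It is also positive for groups of odd order whose center has index $p^3$ \cite{BGL23}. The recent theorem of Tuzzolo on groups with short Jennings series \cite{Tuz26} reaches higher nilpotency classes, but it concerns $\F_p$ and groups whose derived subgroup has exponent $p$. Over arbitrary fields the answer is positive when the center has index $p^2$ \cite{Dre89} and when the group is $2$-generated \cite{BdR21,MS25}. Closest to the present article is the work of Garc\'ia-Lucas and Margolis \cite{GLM24}. They solved the problem for groups of class $2$ with cyclic center, over all fields if $p$ is odd and under a restriction on the field or the group if $p=2$. Kao and Sun \cite{KS26} have since removed that restriction.

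For odd primes we show that the hypothesis on the center can be dropped altogether.

\begin{theorem}\label{TheoremMain}
Let $p$ be an odd prime and let $G$ be any finite $p$-group of nilpotency class at most $2$. If $H$ is a group and $FG\cong FH$ as $F$-algebras for some field $F$ of characteristic $p$, then $G\cong H$.
\end{theorem}

In particular this answers, for odd $p$, the question of Margolis and Sakurai \cite{MS25} whether groups with trivial third dimension subgroup are determined over all fields. Reducing modulo a maximal ideal containing $p$ we also obtain:

\begin{corollary}
Let $G$ be as in Theorem~\ref{TheoremMain} and let $\mathcal O$ be a commutative ring in which $p$ is not invertible. If $\mathcal OG\cong \mathcal OH$ as $\mathcal O$-algebras, then $G\cong H$.
\end{corollary}

The condition on $\mathcal O$ cannot be omitted, as the two non-abelian groups of order $p^3$ have isomorphic complex group algebras.

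The proofs in \cite{GLM24} rest on a classification of the groups involved, which is not available in our generality. We work instead with the grading of $FG$ by the cosets of $G'$. The first ingredient holds in any nilpotency class.

\begin{theorem}\label{TheoremFamily}
Let $k$ be an algebraically closed field of odd characteristic $p$ and let $G$ and $H$ be finite $p$-groups with $kG\cong kH$. Then one can choose isomorphisms $kG\cong kH$ and $G/G'\cong H/H'$ under which the gradings by the cosets of $G'$ and of $H'$ belong to one irreducible family of gradings.
\end{theorem}

A more general form of this is proved in Section~\ref{sec:Families}. A grading by an abelian $p$-group is an action of an infinitesimal diagonalizable group scheme. We make two such actions agree one Frobenius layer at a time, and the anti-automorphism $g\mapsto g^{-1}$ provides the maximality needed in each layer. In Section~\ref{sec:Deformations} we describe all formal deformations of the grading when $G$ has class $2$. In Section~\ref{sec:Proof} we apply these two results twice. The first application recovers the commutator map of $G$. The second, to a larger group in which commutators and powers have been separated, recovers $G$ itself.

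The argument inside a single Frobenius layer is modelled on Premet's work on tori of maximal dimension in restricted Lie algebras \cite{Pre89} and on Farnsteiner's varieties of tori \cite{Far04}. Related theories are developed in \cite{Ser26} for multiplicative subgroups of non-smooth groups and in \cite{BRD21} for tori in Hochschild cohomology. The automorphisms in Lemma~\ref{lem:Flows} were suggested by the wall-crossing automorphisms of quantum tori \cite{KoSo08}. We use no result of these papers.

Our method does not settle the case $p=2$; see Remark~\ref{rem:Even}.

\section{Notation and description of the groups}

\subsection{Notation and general results}
From now on $p$ is an odd prime and $k$ is an algebraically closed field of characteristic $p$. We write $\ZZ(\cdot)$ for the center of a group, ring or Lie ring. For an algebra $A$ let $[A,A]$ be the span of the elements $ab-ba$, and set
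\[
\fc=\fc(A)=\ZZ(A)\cap[A,A].
\]
This is an ideal of $\ZZ(A)$ and is respected by isomorphisms. If all conjugacy classes of a group $\Gamma$ are finite of $p$-power size, then $\fc(k\Gamma)$ is spanned by the non-central class sums, so that
\begin{equation}\label{eq:Center}
\ZZ(k\Gamma)=k\ZZ(\Gamma)\oplus\fc(k\Gamma).
\end{equation}
The following fact is known \cite{BK07}.

\begin{lemma}\label{lem:Class}
If $G$ is a finite $p$-group of class at most $2$ and $kG\cong kH$, then so is $H$.
\end{lemma}
\begin{proof}
Clearly $|H|=|G|$. By \eqref{eq:Center} the algebra determines $|\ZZ(G)|$. The ideal generated by $[kG,kG]$ and the radical of $\ZZ(kG)$ has codimension $|G:\ZZ(G)G'|$, so the algebra also determines $|\ZZ(G)G'|$. The class is at most $2$ exactly when these two orders agree.
\end{proof}

\subsection{The groups}\label{sec:Groups}
By a \emph{Lie ring} we always mean a Lie ring $L$ with finitely generated additive group such that $L'=[L,L]$ is a finite central $p$-group. The product $l*m=l+m+\frac12[l,m]$ turns $L$ into a group $\exp L$. By Baer's correspondence \cite{Bae38}, every finite $p$-group of class at most $2$ has this form for a Lie ring of the same order. We write $k[L]$ for the group algebra of $\exp L$ and $X^l$ for its basis elements, so that
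\[
X^lX^m=X^{l+m+\frac12[l,m]}\qquad\text{and}\qquad X^lX^mX^{-l}X^{-m}=X^{[l,m]}.
\]
Set $N_m=[L,m]$. The class sum of $X^m$ is $X^m\sum_{n\in N_m}X^n$, and therefore
\begin{equation}\label{eq:Nil}
c^p=0\quad\text{for all } c\in\fc(k[L]).
\end{equation}
If $V$ is a quotient of $L/L'$, the \emph{natural $V$-grading} of $k[L]$ gives $X^l$ the degree $\bar l$, the image of $l$ in $V$.

Let now $L$ be finite of $p$-power order and $N=L'$. Choose a free abelian group $E$ of finite rank and an additive map $\sigma\colon E\to L$ which induces a surjection onto $L/N$. The \emph{cover} of $L$ is the Lie ring
\[
\hL=E\oplus N,\qquad [e+n,e'+n']=[\sigma e,\sigma e'].
\]
It depends only on the map $E\to L/N$ and on the commutator map $L/N\times L/N\to N$. We have $\hL'=N$. The map $\eta\colon\hL\to L$, $e+n\mapsto\sigma e+n$, is a surjective homomorphism whose kernel $R$ is central and meets $N$ trivially. Thus $\eta$ maps each conjugacy class bijectively onto a conjugacy class. The induced map of group algebras, also called $\eta$, respects the decomposition \eqref{eq:Center}.

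Let $N_1$ be a second copy of $N$, and write $n_1$ for the copy of $n\in N$. The \emph{double} of $\hL$ is the Lie ring
\[
\tL=\hL\oplus N_1,\qquad [l+n_1,l'+n'_1]=[l,l']_1 .
\]
Its derived subring is $N_1$ and its center is $\ZZ(\hL)\oplus N_1$. The map $\tL\to\hL$, $l+n_1\mapsto l+n$, is a homomorphism of Lie rings. Note that $k[\ZZ(\hL)]$, and hence $k[N]$, is a central subalgebra of both $k[\hL]$ and $k[\tL]$.

\subsection{Group schemes}
All group schemes are affine of finite type over $k$, but need not be smooth. For a finite scheme $W$ we put $|W|=\dim_k k[W]$, where $k[W]$ is its coordinate ring. If $\Delta$ is a finite group scheme, then $\Hom(\Delta,\cK)$ denotes the set of homomorphisms $\Delta\to\cK$, regarded as an affine variety. We use the following standard facts. See \cite[Proposition A.8.10]{CGP15} for (F2) and \cite{DG70} for the others.
\begin{itemize}
\item[(F1)] If $\bG$ is smooth and $\cK$ is a closed subgroup scheme, then $\bG/\cK$ is a smooth variety and $\bG\to\bG/\cK$ is faithfully flat.
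\item[(F2)] If a linearly reductive group scheme $\Delta$ acts on a smooth variety $W$, then the fixed scheme $W^\Delta$ is smooth. A smooth equivariant morphism of smooth varieties induces a smooth morphism of fixed schemes.
\item[(F3)] Extensions of linearly reductive group schemes are linearly reductive, and a connected linearly reductive group scheme is diagonalizable.
\item[(F4)] Homomorphisms $\mu_p^r\to\cK$ correspond functorially to $r$-tuples of commuting elements $t\in\Lie\cK$ with $t^{[p]}=t$.
\end{itemize}
Elements as in (F4) are called \emph{toral}. A \emph{torus} in $\Lie\cK$ is a subspace spanned by commuting toral elements.

For an affine scheme $W$ let $W^{[i]}$ be the closed subscheme defined by the ideal $\{f: f^{p^i}=0\}$. Every morphism $W\to W_1$ maps $W^{[i]}$ into $W_1^{[i]}$. As $k$ is perfect, the image of the Frobenius morphism $W\to W^{(p^i)}$ is the twist $(W^{[i]})^{(p^i)}$. Hence for a group scheme $\cK$, the scheme $\cK^{[i]}$ is a subgroup and $\cK\to(\cK^{[i]})^{(p^i)}$ is a quotient map with infinitesimal kernel. Twisting is base change along an automorphism of $k$. So it gives a bijection on closed subgroups which preserves orders and diagonalizability.

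For a finite abelian $p$-group $V$ let $D_V=\Spec kV$ be the diagonalizable group scheme with character group $V$. Then $D_V^{[i]}=D_{V/\Omega_i(V)}$, where $\Omega_i(V)$ is the subgroup of elements killed by $p^i$. In particular $D_V^{[0]}=D_V$, the group $D_V^{[i]}$ is trivial for large $i$, and $D_V^{[i-1]}/D_V^{[i]}$ is a power of $\mu_p$.

\section{Families of gradings}\label{sec:Families}

In this section $A$ is a finite-dimensional local $k$-algebra with radical $I$ and augmentation $\varepsilon\colon A\to k$. We fix an ideal $\fb\subseteq I$ such that $A/\fb$ is commutative, and a closed subgroup scheme $\cG$ of $\Aut(A)$ which stabilizes $\fb$. Then $\cG$ acts on $Y=\Spec(A/\fb)$. Let $o\colon\cG\to Y$ be the orbit map of the point $\varepsilon$.

For a finite abelian $p$-group $V$, the gradings $A=\bigoplus_{v\in V}A_v$ are the homomorphisms $D_V\to\Aut(A)$. We put $\Gr(V)=\Hom(D_V,\cG)$. A grading $\alpha\in\Gr(V)$ is called \emph{regular} if $o\circ\alpha\colon D_V\to Y$ is an isomorphism. Equivalently, sending $a\in A_v$ to $\varepsilon(a)v$ defines a bijection $A/\fb\to kV$. Regularity is an open condition and is preserved by $\cG(k)$. If $\alpha$ is regular, then it is an embedding and
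\begin{equation}\label{eq:Orders}
|\alpha(D_V)^{[i]}|=|Y^{[i]}|\quad\text{for all } i\ge0.
\end{equation}
An \emph{inversion} of $\alpha$ is a $k$-linear anti-automorphism $\iota$ of $A$ with $\iota^2=1$ which normalizes $\cG$, acts as $-1$ on $I/I^2$, and satisfies $\iota(A_v)=A_{-v}$ for all $v$. The last condition says that conjugation by $\iota$ inverts $\alpha(D_V)$.

\begin{theorem}\label{thm:Gradings}
Let $\alpha\in\Gr(V)$ and $\alpha'\in\Gr(V')$ be regular gradings with inversions $\iota$ and $\iota'$ such that $\iota'\iota\in\cG(k)$. Then there are $g\in\cG(k)$ and an isomorphism $V'\cong V$ under which $\alpha$ and $g\alpha'g^{-1}$ lie in one irreducible component of $\Gr(V)$.
\end{theorem}

Theorem~\ref{TheoremFamily} is the case where $A=kG$, $\cG=\Aut(A)$ and $\fb$ is the ideal generated by $[A,A]$. The inversions are given by $g\mapsto g^{-1}$ on the two group bases. For the proof we need two lemmas.

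\begin{lemma}\label{lem:Open}
Let $\Delta$ be a finite linearly reductive group scheme and $\cK$ a group scheme.
\begin{enumerate}
\item If $\Delta$ is connected, then the connected components of $\Hom(\Delta,\cK)$ are irreducible.
\item If $\pi\colon\cK\to\cH$ is a quotient map, then $\pi_*\colon\Hom(\Delta,\cK)\to\Hom(\Delta,\cH)$ is open.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\alpha\in\Hom(\Delta,\cK)$ and embed $\cK$ in a product $\bG$ of general linear groups. Then $\Delta$ acts on $\bG/\cK$ through $\alpha$, and $(\bG/\cK)^\Delta$ is smooth by (F1) and (F2). Its preimage $P$ in $\bG$ consists of those $g$ for which $g^{-1}\alpha g$ has values in $\cK$. The representations of $\Delta$ are the modules of a semisimple algebra. So the $\bG$-orbits in $\Hom(\Delta,\bG)$ are open and the orbit maps are open. Restricting to the preimage of $\Hom(\Delta,\cK)$, we see that
\[
c\colon P\to\Hom(\Delta,\cK),\qquad g\mapsto g^{-1}\alpha g,
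\]
is open.

(1) We may assume that $\cK$ is connected, and hence irreducible. The map $P\to(\bG/\cK)^\Delta$ is open with irreducible fibers. Therefore the preimage of the connected component of the base point is open and irreducible. Its image under $c$ is an irreducible open neighborhood of $\alpha$. As $\alpha$ is arbitrary, (1) follows.

(2) Embed $\cK$ and $\cH$ in general linear groups $\bG_1$ and $\bG_2$, and embed $\cK$ in $\bG=\bG_1\times\bG_2$ by $(\mathrm{id},\pi)$. Let $P_2\subseteq\bG_2$ and $c_2$ be defined like $P$ and $c$, starting from $\pi\alpha$. The $\Delta$-equivariant projection $\bG/\cK\to\bG_2/\cH$ is flat, because its composite with $\bG\to\bG/\cK$ is flat. Its fibers are isomorphic to the smooth variety $\bG_1/\ker\pi$. So it is smooth, and by (F2) so is $(\bG/\cK)^\Delta\to(\bG_2/\cH)^\Delta$. Moreover,
\[
\bG\to(\bG/\cK)\times_{\bG_2/\cH}\bG_2
\]
is the quotient map by $\ker\pi\times1$, which is flat. The projection $q\colon P\to P_2$ is a composite of base changes of these last two maps. Hence it is flat, and so open. If $W$ is an open neighborhood of $\alpha$, then $\pi_*(W)$ contains the open neighborhood $c_2(q(c^{-1}(W)))$ of $\pi\alpha$.
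\end{proof}

\begin{lemma}\label{lem:Free}
Let $\iota$ be an inversion of some grading, and let $S\subseteq\cG^{[j]}$ be a finite connected diagonalizable subgroup which is inverted by $\iota$. Then $|S|\le|Y^{[j]}|$.
\end{lemma}

\begin{proof}
The stabilizer $S_0$ of $\varepsilon$ in $S$ preserves $I$, so it defines a grading of $I/I^2$ by an abelian $p$-group. The map $\iota$ sends the component of degree $w$ to the component of degree $-w$. But $\iota$ is a scalar on $I/I^2$ and $p$ is odd, so only the degree $0$ occurs. Hence $A$ is generated by elements of degree $0$, and $S_0=1$. Thus $o$ embeds $S$ as a closed subscheme of $Y$, and the image lies in $Y^{[j]}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Gradings}]
The automorphism $u=\iota'\iota$ is trivial on $I/I^2$, so it has $p$-power order. It is inverted by $\iota'$. Let $g$ be the power of $u$ with $g^2=u^{-1}$. Then $g\iota'g^{-1}=g^2\iota'=\iota$. Replacing $\alpha'$ by $g\alpha'g^{-1}$, we may assume that $\iota'=\iota$.

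Write $D=D_V$ and $D'=D_{V'}$. We prove the following claim by descending induction on $i$.

\medskip
\noindent\textbf{Claim}: One can replace $\alpha$ and $\alpha'$ by regular gradings with inversion $\iota$, in the same connected components of $\Gr(V)$ and $\Gr(V')$, such that $\alpha(D)^{[i]}=\alpha'(D')^{[i]}$.
\medskip

For $i=0$ this says that the two gradings coincide up to an isomorphism $V'\cong V$. The theorem then follows from Lemma~\ref{lem:Open}(1).

The claim is trivial for large $i$. So let $i\ge1$ and assume that $\alpha(D)^{[i]}=\alpha'(D')^{[i]}$. Call this subgroup $Q$. Its centralizer $\cC$ in $\cG$ contains $\alpha(D)$ and $\alpha'(D')$ and is normalized by $\iota$. Also $Q$ is a central subgroup of $\cC^{[i-1]}$. The Frobenius morphism induces a quotient map
\[
\pi\colon\cC\to\cH=(\cC^{[i-1]}/Q)^{(p^{i-1})}
\]
with infinitesimal kernel, and $\iota$ acts on $\cH$ compatibly with $\pi$. By \eqref{eq:Orders} both $\pi\alpha(D)$ and $\pi\alpha'(D')$ are isomorphic to $\mu_p^r$, where
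\[
p^r|Q|=|Y^{[i-1]}|.
\]
If $r=0$ there is nothing to do, so let $r\geq1$. Let $\fs$ be the $(-1)$-eigenspace of $\iota$ on $\Lie\cH$. It is closed under the $p$-map because $p$ is odd, and it contains the Lie algebras of $\pi\alpha(D)$ and $\pi\alpha'(D')$.

We first show that every torus $\ft\subseteq\fs$ has dimension at most $r$. By (F4), $\ft$ is the Lie algebra of a subgroup of $\cH$ isomorphic to $\mu_p^{\dim\ft}$. Let $S(\ft)\subseteq\cC^{[i-1]}$ be the corresponding subgroup containing $Q$. It is connected and, by (F3), diagonalizable. The involution $\iota$ inverts $Q$ and $S(\ft)/Q$. Since the character group of $S(\ft)$ has odd order, $\iota$ inverts $S(\ft)$. Now Lemma~\ref{lem:Free} gives $p^{\dim\ft}|Q|\le p^r|Q|$.

Fix an integer $e\ge\dim\Lie\cH$. For $y\in\fs$ put $z_j=y^{[p]^{e+j}}$, $j\ge0$. These elements commute and the $p$-map is bijective on their span $\ft(y)$. So $\ft(y)$ is a torus in $\fs$. Let $U\subseteq\fs$ be the open set on which $z_0,\dots,z_{r-1}$ are linearly independent. On $U$ they form a basis of $\ft(y)$ by the previous paragraph. Hence $z_r=\sum_{j<r}a_jz_j$ with regular functions $a_j$ on $U$. An element $\sum_{j<r}b_jz_j$ is toral if and only if
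\[
b_j=b_{j-1}^p+a_jb_{r-1}^p\qquad(0\le j<r,\quad b_{-1}=0).
\]
The Jacobian matrix of these equations with respect to the $b_j$ is the identity. Therefore the variety
\[
\widetilde U=\{(y,t_1,\dots,t_r):\ y\in U,\ \ t_1,\dots,t_r\text{ is a toral basis of }\ft(y)\}
\]
is \'etale over $U$. In particular $\widetilde U\to U$ is open.

Write $\pi\alpha$ as the composite of a quotient map $D\to\mu_p^r$ and the embedding $\mu_p^r\to\cH$ given by a toral basis $t_1,\dots,t_r$. Let $x=\sum\lambda_jt_j$, where the $\lambda_j\in k$ are linearly independent over $\F_p$. By Moore's determinant, $(x,t_1,\dots,t_r)\in\widetilde U$.

Let $\Delta=D\rtimes\langle\iota\rangle$, where $\langle\iota\rangle$ has order $2$ and acts by inversion. This group scheme is linearly reductive. Extend $\alpha$ and $\pi$ to $\Delta\to\cC\rtimes\langle\iota\rangle\to\cH\rtimes\langle\iota\rangle$ by $\iota\mapsto\iota$. By (F4) and the fixed quotient map $D\to\mu_p^r$, the toral bases define a morphism
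\[
\widetilde U\to\Hom(\Delta,\cH\rtimes\langle\iota\rangle),
\]
which sends $(x,t_1,\dots,t_r)$ to $\pi\alpha$, and all homomorphisms in its image send $\iota$ to $\iota$. Let $W\subseteq\Hom(\Delta,\cC\rtimes\langle\iota\rangle)$ consist of the homomorphisms whose restriction to $D$ is regular and lies in the connected component of $\alpha$ in $\Gr(V)$. This is an open neighborhood of $\alpha$. By Lemma~\ref{lem:Open}(2), the preimage of $\pi_*(W)$ in $\widetilde U$ is open and non-empty. So its image $U_\alpha$ in $\fs$ is open and non-empty.

For each $y\in U_\alpha$ there is thus an $\alpha_1\in W$ such that $\pi\alpha_1(\iota)=\iota$ and $\pi\alpha_1(D)$ is the subgroup belonging to $\ft(y)$. Since $\pi$ is injective on $k$-points, $\alpha_1(\iota)=\iota$. Hence $\iota$ is an inversion of the grading $\alpha_1$. Moreover $\alpha_1(D)^{[i-1]}\subseteq S(\ft(y))$, and both groups have order $|Y^{[i-1]}|$ by \eqref{eq:Orders}. Therefore
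\[
\alpha_1(D)^{[i-1]}=S(\ft(y)).
\]
The same construction for $\alpha'$ gives a non-empty open set $U_{\alpha'}\subseteq\fs$. As $\fs$ is a vector space, there is some $y\in U_\alpha\cap U_{\alpha'}$. The resulting gradings $\alpha_1$ and $\alpha_1'$ satisfy the claim for $i-1$.
\end{proof}

We will use irreducibility in the following form.

\begin{lemma}\label{lem:Generic}
Let $\alpha$ and $\alpha'$ lie in one irreducible component of $\Gr(V)$. Then there are $V$-gradings $\alpha_s$ and $\alpha'_s$ of the $k[[s]]$-algebra $A[[s]]$ which reduce modulo $s$ to $\alpha$ and $\alpha'$, an algebraically closed field $K$, and two $k$-embeddings $k[[s]]\to K$, such that $\alpha_s$ under the first embedding and $\alpha'_s$ under the second induce the same grading of $A\otimes_kK$.
\end{lemma}

\begin{proof}
Two distinct points of an irreducible variety lie on an irreducible curve \cite[\S6]{Mum70}. Normalizing, we get a morphism from a smooth irreducible curve to $\Gr(V)$ whose image contains $\alpha$ and $\alpha'$. If $\alpha=\alpha'$ we take a constant morphism. Let $\alpha_s$ and $\alpha'_s$ be the gradings over the completed local rings at points above $\alpha$ and $\alpha'$. The fraction fields of these two rings are extensions of the function field of the curve. Let $K$ be an algebraically closed field containing both extensions.
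\end{proof}

We call the grading of $A\otimes_k K$ in this lemma a \emph{common generic grading} for $\alpha$ and $\alpha'$.

\section{Deformations of the natural grading}\label{sec:Deformations}

Let $L$ be a finite Lie ring of $p$-power order. Let $N$, $\hL$, $\tL$ and $\eta$ be as in Section~\ref{sec:Groups}, and put $\Gamma=\exp\hL$ and $Z=\ZZ(\hL)$. A $k[[s]]$-algebra automorphism $\theta$ of $k[\hL][[s]]$ preserves the center. It also preserves the $s$-adic closure of the span of the commutators, and hence $\fc[[s]]$. By \eqref{eq:Center} it induces an automorphism $\theta_Z$ of $k[Z][[s]]$. In the same way an automorphism $\tilde\theta$ of $k[\tL][[s]]$ induces an automorphism $\tilde\theta_Z$ of $k[Z\oplus N_1][[s]]$.

We call a pair $(\theta,\tilde\theta)$ of such automorphisms \emph{admissible} if both are the identity modulo $s$ and
\[
\theta_Z(X^n)=X^n,\qquad \tilde\theta_Z(X^{n_1})=X^{n_1},\qquad \tilde\theta_Z(X^z)=\theta_Z(X^z)
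\]
for all $n\in N$ and $z\in Z$. Admissible pairs are closed under composition and under $s$-adic limits.

The next lemma shows that every derivation of $k[\hL]$ can be integrated to an admissible pair.

\begin{lemma}\label{lem:Flows}
Let $m\in\hL$ and let $\Gamma$ act on $\F_p[N_m]$ by $l\cdot X^n=X^{n+[l,m]}$. Let $f\colon\Gamma\to\F_p[N_m]$ be a $1$-cocycle, $\lambda\in k$ and $j\ge1$. Then there is an admissible pair $(\theta,\tilde\theta)$, congruent to the identity modulo $s^j$, such that
\[
\theta(X^l)\equiv X^l+\lambda s^jf(l)X^mX^l\mod s^{j+1}\qquad\text{for all } l\in\hL.
\]
\end{lemma}

\begin{proof}
Let $M_0$ and $M_1$ be free abelian groups with bases $e_n$ $(n\in N_m)$ and $e'_n$ $(n\in pN_m)$. Let $l\in\Gamma$ act on them by adding $[l,m]$, respectively $p[l,m]$, to the index. Then $M_0\cong\Z[\Gamma/\Gamma_0]$ and $M_1\cong\Z[\Gamma/\Gamma_1]$, where $\Gamma_0$ and $\Gamma_1$ are the centralizers of $m$ and $pm$. Define $\tau\colon M_0\to M_1$ by $\tau(e_n)=e'_{pn}$ and set
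\[
P=(M_0\oplus M_1)/\{(px,-\tau x):x\in M_0\}.
\]
Pushing out $0\to M_0\xrightarrow{p}M_0\to\F_p[N_m]\to0$ along $\tau$ gives an exact sequence of $\Gamma$-modules
\begin{equation}\label{eq:Pushout}
0\to M_1\to P\to\F_p[N_m]\to0.
\end{equation}

We claim that $f$ lifts to a cocycle $\hat f\colon\Gamma\to P$. As coboundaries lift, it suffices to show that the connecting map $H^1(\Gamma,\F_p[N_m])\to H^2(\Gamma,M_1)$ is zero. By Shapiro's lemma, under which $\tau$ induces corestriction, this is the composite
\[
\Hom(\Gamma_0,\F_p)\xrightarrow{\ \cores\ }\Hom(\Gamma_1,\F_p)\to H^2(\Gamma_1,\Z),
\]
where the second map is the Bockstein homomorphism. Let $\chi\in\Hom(\Gamma_0,\F_p)$ and $n\in N$. Since $n$ is central, the transfer formula gives
\[
(\cores\chi)(n)=|\Gamma_1:\Gamma_0|\,\chi(n)=|N_m:pN_m|\,\chi(n).
\]
This is zero if $N_m\ne0$. If $N_m=0$ it is zero as well, because then $\chi$ is defined on $\Gamma$ and $N=\Gamma'$. So $\cores\chi$ factors through $\Gamma_1/N$, which is a subgroup of $E$ and hence free abelian. Therefore $\cores\chi$ lifts to a homomorphism into $\Z$, and its Bockstein vanishes. This proves the claim.

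Put $y=\lambda s^jX^m$. The units $1+X^ny$, $n\in N$, commute with each other, and $(1+X^ny)^p=1+X^{pn}y^p$. Hence
\[
e_n\mapsto1+X^ny,\qquad e'_n\mapsto1+X^ny^p
\]
defines a homomorphism $\kappa$ from $P$ to the unit group of $k[\hL][[s]]$. It is equivariant when $\Gamma$ acts on the units by conjugation. The cocycle identity shows that
\[
\theta(X^l)=\kappa(\hat f(l))X^l
\]
defines an endomorphism of $k[\hL][[s]]$. It satisfies the required congruence. In particular it is the identity modulo $s$, and so an automorphism. Define $\tilde\theta$ on $k[\tL][[s]]$ by the same formulas. Here $y=\lambda s^jX^m$ with $m\in\hL\subseteq\tL$, the element $X^{n_1}$ replaces $X^n$ in the definition of $\kappa$, and $\hat f$ is pulled back along $\tL\to\hL$.

It remains to compute $\theta_Z$ and $\tilde\theta_Z$. For $z\in Z$ the value $\hat f(z)$ is fixed by $\Gamma$. By \eqref{eq:Pushout}, the fixed points in $P$ are generated by $\nu_0=\sum e_n$ and $\nu_1=\sum e'_n$. We have
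\[
\kappa(\nu_0)=\prod_{n\in N_m}(1+X^ny)=\sum_{i=0}^{|N_m|}\Big(\sum_{T\subseteq N_m,\ |T|=i}X^{\sum T}\Big)y^i,
\]
where $\sum T$ is the sum of the elements of $T$. Each term of the outer sum is central. If $iN_m\ne0$, then the $i$-th term is supported on non-central elements, so it lies in $\fc[[s]]$. If $iN_m=0$, then translating $T$ by an element of $N_m$ does not change $\sum T$. The only subsets fixed by all translations are $\emptyset$ and $N_m$, and the other orbits have size divisible by $p$. So the $i$-th term vanishes unless $i=0$ or $i=|N_m|$. Finally $\sum N_m=0$, since $|N_m|$ is odd. Thus
\[
\kappa(\nu_0)\equiv1+y^{|N_m|}=(1+y)^{|N_m|}\mod\fc[[s]].
\]
The same computation with $y^p$ and $N_{pm}=pN_m$ gives $\kappa(\nu_1)\equiv(1+y)^{p|pN_m|}$.

Let $\deg\colon P\to\Z$ be the $\Gamma$-invariant homomorphism with $e_n\mapsto1$ and $e'_n\mapsto p$. Then $d=\deg\circ\hat f\colon\Gamma\to\Z$ is a group homomorphism, so $d(N)=0$. We have shown that
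\[
\theta_Z(X^z)=(1+y)^{d(z)}X^z\qquad(z\in Z).
\]
Repeating the computation in $k[\tL][[s]]$ gives $\tilde\theta_Z(X^{z+n_1})=(1+y)^{d(z)}X^{z+n_1}$. Hence the pair is admissible.
\end{proof}

\begin{proposition}\label{prop:Straighten}
Let $V$ be a quotient of $L/N$. Let $k[L][[s]]=\bigoplus_{v\in V}B_v$ be a grading of $k[[s]]$-algebras which reduces modulo $s$ to the natural $V$-grading. Then there is an admissible pair $(\theta,\tilde\theta)$ such that $\eta\theta(X^l)\in B_{\bar l}$ for all $l\in\hL$.
\end{proposition}

\begin{proof}
We construct admissible pairs $(\theta_j,\tilde\theta_j)$ such that $\eta\theta_j(X^l)\in B_{\bar l}$ modulo $s^j$ for all $l$. For $j=1$ we take the identity. Given the $j$-th pair, write
\[
\eta\theta_j(X^l)=u_l+s^jw_l\qquad\text{with } u_l\in B_{\bar l},\quad w_l\in\bigoplus_{v\ne\bar l}B_v.
\]
Compare the components of degree different from $\bar l+\bar m$ in $\eta\theta_j(X^{l*m})=\eta\theta_j(X^l)\,\eta\theta_j(X^m)$. This gives
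\[
w_{l*m}\equiv w_lu_m+u_lw_m\mod s.
\]
As $u_l\equiv\eta(X^l)$ modulo $s$, the reduction of $w_l\,\eta(X^{-l})$ modulo $s$ is a $1$-cocycle on $\Gamma$ with values in $k[L]$, on which $\Gamma$ acts by conjugation.

The module $k[L]$ is the direct sum of the modules $\eta(k[N_m]X^m)\cong k[N_m]$, where $m$ runs through lifts of representatives of the conjugacy classes. Since $\Gamma$ is finitely generated, every cocycle with values in $k[N_m]$ is a $k$-linear combination of cocycles with values in $\F_p[N_m]$. Composing finitely many pairs from Lemma~\ref{lem:Flows}, we therefore get an admissible pair $(\psi,\tilde\psi)$, congruent to the identity modulo $s^j$, such that
\[
\eta\psi(X^l)\equiv\eta(X^l)-s^jw_l\mod s^{j+1}.
\]
Put $\theta_{j+1}=\theta_j\psi$ and $\tilde\theta_{j+1}=\tilde\theta_j\tilde\psi$. Then $\eta\theta_{j+1}(X^l)\equiv u_l$ modulo $s^{j+1}$, as required. The sequence of pairs converges $s$-adically, and its limit has the desired property.
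\end{proof}

\begin{corollary}\label{cor:Commutators}
In the situation of Proposition~\ref{prop:Straighten}, assume that the kernel of $L\to V$ is central, and let $K$ be a field containing $k[[s]]$. In the induced grading of $K[L]$ the component of degree $0$ is central and every component contains a unit. If $u$ and $u'$ are homogeneous units of degrees $\bar l$ and $\bar m$, where $l,m\in\hL$, then
\[
uu'u^{-1}u'^{-1}=\eta\theta(X^{[l,m]})\equiv X^{[l,m]}\mod\fc(K[L]).
\]
\end{corollary}

\begin{proof}
Let $l$ run through a set of lifts of the elements of $L$. The units $\eta\theta(X^l)$ are homogeneous, and they form a basis of $k[L][[s]]$ because they do so modulo $s$. Those of degree $0$ are central. So $u$ and $u'$ differ from $\eta\theta(X^l)$ and $\eta\theta(X^m)$ by central units, which gives the equality. The congruence holds because $\theta_Z$ fixes $k[N]$.
\end{proof}

\section{Proof of Theorem~\ref{TheoremMain}}\label{sec:Proof}

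Extending scalars, we may assume that $F=k$ is algebraically closed. By Lemma~\ref{lem:Class} we can write $G=\exp L_G$ and $H=\exp L_H$ for finite Lie rings with $k[L_G]\cong k[L_H]$. We have to show that $L_G\cong L_H$. A subscript $G$ or $H$ indicates to which of the two an object belongs.

\subsection{The commutator map}
Identify the two group algebras with one algebra $A$. By Theorem~\ref{TheoremFamily} we can choose this identification, and an identification $V=L_G/N_G=L_H/N_H$, so that the two natural $V$-gradings lie in one irreducible family. Lemma~\ref{lem:Generic} gives a common generic grading
\[
A\otimes_kK=\bigoplus_{v\in V}A_v .
\]
Fix a free abelian group $E$ of finite rank mapping onto $V$, and let $\Lambda$ be the kernel. Use this map to form the covers of both $L_G$ and $L_H$.

Proposition~\ref{prop:Straighten} provides admissible pairs $(\theta_G,\tilde\theta_G)$ and $(\theta_H,\tilde\theta_H)$. Composing $\eta\theta_G$ and $\eta\theta_H$ with the respective embeddings $k[[s]]\to K$, we obtain $K$-algebra homomorphisms
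\[
\vartheta_G\colon K[\hL_G]\to A\otimes_kK\qquad\text{and}\qquad\vartheta_H\colon K[\hL_H]\to A\otimes_kK.
\]
They send each $X^l$ to a unit in $A_{\bar l}$, and they map $K[N_G]$ and $K[N_H]$ isomorphically onto $A_0$.

By Corollary~\ref{cor:Commutators}, the group generated by the commutators of homogeneous units is both the image of $N_G$ under $\vartheta_G$ and the image of $N_H$ under $\vartheta_H$. We use this to identify $N_G$ and $N_H$ with one group $N$, so that $\vartheta_G$ and $\vartheta_H$ agree on $K[N]$. By the same corollary the two commutator maps $V\times V\to N$ then coincide. Hence $L_G$ and $L_H$ have the same cover $\hL=E\oplus N$ and the same double $\tL$. They differ only in the kernels $R_G,R_H\subseteq\hL$. Each of these projects isomorphically onto $\Lambda$.

\subsection{Separating powers from commutators}
Consider the finite Lie ring
\[
M_G=\tL/pR_G,\qquad\text{of order }\ |E:p\Lambda|\,|N|^2 .
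\]
It contains $N\oplus N_1$, and its derived subring is $N_1$. Its quotient by the central subgroup $(R_G+N_1)/pR_G$ is the additive group of $L_G$, which we denote by $L_G^+$. Let $\fb_G$ be the kernel of the homomorphism from $K[M_G]$ onto the commutative group algebra of $L_G^+$. Define $M_H$, $L_H^+$ and $\fb_H$ in the same way.

\begin{proposition}\label{prop:Double}
There is an isomorphism of $K$-algebras $\Phi\colon K[M_H]\to K[M_G]$ such that $\Phi(\fb_H)=\fb_G$ and $\Phi(X^n)\equiv X^n$ modulo $\fc$ for all $n\in N\oplus N_1$.
\end{proposition}

\begin{proof}
We first work with one of the two groups and omit the subscript. Compose $\tilde\theta$ with the projection onto $k[M][[s]]$ and the embedding $k[[s]]\to K$. This gives a $K$-algebra homomorphism
\[
\Theta\colon K[\tL]\to K[M].
\]
It is surjective, since $\tilde\theta$ is the identity modulo $s$. By admissibility,
\begin{equation}\label{eq:FixN}
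\Theta(X^n)\equiv X^n\mod\fc\qquad(n\in N\oplus N_1).
\end{equation}

Let $r\in\Lambda$. The unit $\eta\theta(X^r)$ has degree $0$. So there is a unique $\omega(r)\in k[N][[s]]$ with $\eta\theta(X^r-\omega(r))=0$. We also write $\omega(r)$ for its image in $K[N]$. Since $\eta$ respects the decomposition \eqref{eq:Center}, the element $\theta_Z(X^r-\omega(r))$ is killed by $\eta$. It therefore lies in $\fa[[s]]$, where $\fa$ is the ideal of $k[\ZZ(\hL)]$ generated by the elements $X^\rho-1$ with $\rho\in R$. By admissibility,
\[
\tilde\theta(X^r-\omega(r))\in\fa[[s]]+\fc(k[\tL])[[s]].
\]
The images of $\fa$ and $\fc(k[\tL])$ in $K[M]$ are central and contained in $\fb$. They consist of elements with zero $p$-th power, by the definition of $M$ and by \eqref{eq:Nil}. Together with \eqref{eq:FixN} this gives the inclusions $\supseteq$ in
\begin{align}
\ker\Theta&=\big\langle (X^r-\omega(r))^p\ :\ r\in\Lambda\big\rangle,\label{eq:Kernel}\\
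\Theta^{-1}(\fb)&=\big\langle X^r-\omega(r),\ X^{n_1}-1\ :\ r\in\Lambda,\ n\in N\big\rangle.\label{eq:Ideal}
\end{align}
The two ideals on the right have codimension at most $|E:p\Lambda|\,|N|^2=|M|$ and $|E:\Lambda|\,|N|=|L|$, respectively. Since $\Theta$ is surjective, both inclusions are equalities.

We now compare the two groups. For $e\in E$ the units $\vartheta_G(X^e)$ and $\vartheta_H(X^e)$ have the same degree. So there is a unique unit $h(e)\in K[N]$ with
\[
\vartheta_H(X^e)=\vartheta_G(h(e)X^e).
\]
As $\vartheta_G$ and $\vartheta_H$ agree on the central subalgebra $K[N]$, the map $h\colon E\to K[N]^\times$ is a homomorphism, and $\omega_H(r)=h(r)\omega_G(r)$ for $r\in\Lambda$. Hence
\[
\gamma(X^{e+n})=h(e)X^{e+n}\qquad(e\in E,\ n\in N\oplus N_1)
\]
defines an automorphism $\gamma$ of $K[\tL]$. It fixes $K[N\oplus N_1]$ and satisfies
\[
\gamma(X^r-\omega_H(r))=h(r)\,(X^r-\omega_G(r)).
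\]
By \eqref{eq:Kernel}, the surjections $\Theta_H$ and $\Theta_G\gamma$ have the same kernel. So there is an isomorphism $\Phi$ with $\Phi\Theta_H=\Theta_G\gamma$. It maps $\fb_H$ onto $\fb_G$ by \eqref{eq:Ideal}. The congruences follow from \eqref{eq:FixN}, because $\Phi$ respects $\fc$.
\end{proof}

\subsection{The isomorphism of the groups}
We now take $K$ as the ground field. Use $\Phi$ to identify $K[M_G]$ and $K[M_H]$ with one local algebra $B$, and put $\fb=\fb_G=\fb_H$. For $n\in N\oplus N_1$ let $x_n$ be the class of $X^n$ in $\ZZ(B)/\fc$. This class is the same for the two group bases, and different $n$ give different classes.

The subspaces $\ZZ(B)$ and $\fc$ are stable under the group scheme $\Aut(B)$, since their formation commutes with base change. Let $\cG\subseteq\Aut(B)$ be the closed subgroup scheme which
\begin{itemize}
\item stabilizes the ideal $\fb$,
\item stabilizes the line $Kx_n$ for every $n\in N$, and
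\item fixes $x_{n_1}$ for every $n_1\in N_1$.
\end{itemize}
The natural gradings of $B$ by $L_G^+$ and by $L_H^+$ take values in $\cG$ and are regular. The two anti-automorphisms $X^l\mapsto X^{-l}$ preserve $\fb$ and send $x_n$ to $x_{-n}$ for all $n\in N\oplus N_1$. So they are inversions of these gradings, and their product lies in $\cG(K)$.

By Theorem~\ref{thm:Gradings} there are $g\in\cG(K)$ and an additive isomorphism $f\colon L_H^+\to L_G^+$ under which the first grading and the $g$-conjugate of the second lie in one irreducible component of $\Gr(L_G^+)$. Replace $\Phi$ by $g\Phi$. This changes neither the lines $Kx_n$ for $n\in N$ nor the elements $x_{n_1}$. We check that $f$ is an isomorphism of Lie rings.

Let $n\in N$. The line $Kx_n$ is homogeneous for every grading in $\Gr(L_G^+)$. Its degree is locally constant, since each of the finitely many possible degrees defines a closed subset. The degree is $n$ for the first grading and $f(n)$ for the second. Hence
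\begin{equation}\label{eq:IdentityOnN}
f(n)=n\qquad(n\in N).
\end{equation}

Next let $l,m\in L_H$. Take a common generic grading for our two gradings, as in Lemma~\ref{lem:Generic}. The kernels of $M_G\to L_G^+$ and $M_H\to L_H^+$ are central, so Corollary~\ref{cor:Commutators} applies to both $M_G$ and $M_H$. Choose homogeneous units of degrees $f(l)$ and $f(m)$. By the corollary for $M_G$, the class of their commutator modulo $\fc$ is $x_{[f(l),f(m)]_1}$. By the corollary for $M_H$ it is $x_{[l,m]_1}$. Together with \eqref{eq:IdentityOnN} this yields
\[
[f(l),f(m)]=[l,m]=f([l,m]).
\]
Thus $L_H\cong L_G$, and so $H\cong G$. This completes the proof of Theorem~\ref{TheoremMain}.\qed

\begin{remark}\label{rem:Even}
The assumption that $p$ is odd enters in three ways. It is needed for Baer's correspondence. It is needed in Lemma~\ref{lem:Flows}, where we used that the elements of $N_m$ sum to zero. Most seriously, Section~\ref{sec:Families} uses that an inversion generates a linearly reductive group and excludes non-zero degrees in Lemma~\ref{lem:Free}. We have no substitute for the inversion in characteristic $2$.
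\end{remark}

Thus the following part of the problem for class $2$ remains open. For groups with cyclic center it is solved in \cite{GLM24,KS26}.

\begin{problem}
Is every finite $2$-group of nilpotency class $2$ determined by its group algebra over any field of characteristic $2$?
\end{problem}

\end{document}
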